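\documentclass[10pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\Zd}{\mathbb Z^d}
\newcommand{\p}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathscr C}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\orig}{\mathbf 0}
\newcommand{\lr}{\longleftrightarrow}
\newcommand{\thr}[1]{\xleftrightarrow{\ #1\ }}
\newcommand{\Piv}{\textsf{Piv}}
\newcommand{\wh}{\widehat}

\title{Critical site percolation in dimension nineteen and above}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
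We prove the triangle condition and a two-sided infra-red bound for site percolation on $\Zd$ in every dimension $d\ge19$, and we show that the critical two-point function is asymptotic to a multiple of $|x|^{2-d}$. The proof combines differential inequalities with a lace expansion that cuts only at a sparse random set of pivotal sites. All numerical estimates can be checked with a pocket calculator.
\end{abstract}

\section{Introduction}
\subsection{Site percolation and its two-point function}
Give each site of $\Zd$ an independent \emph{label}, uniform in $[0,1]$. A site is \emph{occupied} at parameter $p$ if its label is at most $p$, and $\omega$ denotes the set of occupied sites. We use the conventions of Heydenreich and Matzke~\cite{HM20}. Paths are self-avoiding nearest-neighbor paths, and a path is \emph{occupied} if its inner sites are occupied. We write $x\lr y$ if $x\ne y$ and an occupied path joins $x$ to $y$. With $\delta$ the indicator function of the origin $\orig$, set
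\[ \tau_p(x)=\p_p(\orig\lr x),\qquad g_p=\delta+p\tau_p,\qquad \chi(p)=\sum_x g_p(x). \]
Thus $g_p(x)$ is the probability that $x$ lies in the \emph{cluster} $\C(\orig)=\{\orig\}\cup\{y\in\omega:\orig\lr y\}$, and the \emph{susceptibility} $\chi(p)$ is the expected size of this cluster. The \emph{critical point} is $p_c=\inf\{p:\p_p(|\C(\orig)|=\infty)>0\}$.

\subsection{Main results}
We write $\ast$ for convolution, $|x|$ for the Euclidean norm, and $\wh f(k)=\sum_x\e^{\mathrm ik\cdot x}f(x)$ for $k\in(-\pi,\pi]^d$. Let $D$ be the uniform distribution on the $2d$ neighbors of $\orig$. The \emph{triangle diagram} is $\triangle_p=\sup_x p^2\tau_p^{\ast3}(x)$, and the \emph{triangle condition} states that $\triangle_{p_c}<\infty$.

\begin{theorem}[Triangle condition and infra-red bound for $d\ge19$]\label{thm:main}
Let $d\ge19$. Then $2dp_c<1.09$ and the triangle condition holds. Moreover, there are $c,C>0$, depending only on $d$, such that for all $p<p_c$ and all $k$,
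\begin{equation}\label{eq:IR}
\frac{c}{\chi(p)^{-1}+1-\wh D(k)}\le 1+p\wh\tau_p(k)\le\frac{C}{\chi(p)^{-1}+1-\wh D(k)}.
\end{equation}
\end{theorem}

\begin{theorem}[Decay at the critical point]\label{thm:decay}
Let $d\ge19$. There is $A=A(d)>0$ such that, for every $\varepsilon>0$,
\[ \tau_{p_c}(x)=A|x|^{2-d}+O(|x|^{-d+\varepsilon})\qquad\text{as }|x|\to\infty. \]
\end{theorem}

\subsection{Consequences of the main results}
The main theorem of~\cite{HM20} gives an unspecified $d_0$ and a constant $C$ such that, for $d>d_0$ and $p\le p_c$,
\begin{equation}\label{eq:HM}
p|\wh\tau_p(k)|\le\frac{|\wh D(k)|+C/d}{1-\wh D(k)},\qquad\triangle_p\le C/d.
\end{equation}
Theorem~\ref{thm:main} covers the finitely many dimensions $19\le d\le d_0$, the case $p=p_c$ following by a limit (see Section~\ref{sec:decay}). After enlarging $C$, we obtain:

\begin{corollary}[An explicit threshold]
The bounds~\eqref{eq:HM} hold for all $d\ge19$, with $C$ independent of $d$.
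\end{corollary}

As explained in~\cite[Section 1.3]{HM20}, the triangle condition implies through~\cite{AN84,BA91,Ngu87} that the critical exponents $\gamma$, $\beta$, $\delta$ and $\Delta$ take the mean-field values $1$, $1$, $2$ and $2$. These conclusions therefore hold for $d\ge19$. Our theorems add that $\eta=0$, both in Fourier space and in $x$-space. We also show in~\eqref{eq:gyration} that the correlation length of order two is comparable to $(p_c-p)^{-1/2}$.

\subsection{Discussion of literature and results}
For \emph{bond} percolation, Hara and Slade proved the triangle condition in high dimension~\cite{HS90} and later announced that $d\ge19$ suffices~\cite{HS94}. The best known range is $d\ge11$, obtained with computer assistance by Fitzner and van der Hofstad~\cite{FH17}. The decay $|x|^{2-d}$ for nearest-neighbor bond percolation is proved in~\cite{Har08,FH17}.

For \emph{site} percolation, the lace expansion was developed in~\cite{HM20}. We know of no work that gives a value for $d_0$, or that proves Theorem~\ref{thm:decay} in any dimension. The closest result to the latter is that of Dickson and Liu~\cite{DL25} for the random connection model. The site model is further from mean-field than the bond model: $(2d-1)p_c-1$ is of order $d^{-1}$ for sites~\cite{HM22} and of order $d^{-2}$ for bonds. That our threshold equals the one in~\cite{HS94} is a coincidence.

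Our proof has two parts. The first proves the triangle condition from upper and lower bounds on $\partial_p\tau_p$, which go back to Aizenman and Newman~\cite{AN84}. Duminil-Copin, Markar, Panis and Slade~\cite{DMPS26} showed that such bounds can drive a bootstrap argument without a lace expansion, at the price of a small loss in the exponents. We follow this strategy, and the exponents in Lemmas~\ref{lem:spread} and~\ref{lem:square} have counterparts in their work. Two new ingredients make it numerically effective. We bound the error term by a sum over \emph{induced} cycles, which are much rarer than closed walks. We also close the hierarchy of inequalities for the convolution powers of $\tau_p$ by a differential inequality for each single Fourier mode.

The second part removes the loss in the exponents. We run the expansion of~\cite{HM20}, but cut only at pivotal sites with label in $(q,p]$, where $q$ is close to $p_c$. The expansion then converges because of the one number estimated in the first part. All other diagrams need only be finite. Blanc-Renaudie~\cite{Bla26} used a related decomposition for bond percolation, into $q$-clusters joined by sprinkled edges, and observed that only consecutive clusters interact to leading order. He treats this interaction by a Markov chain and proves that mean-field behavior is semi-decidable, without obtaining new dimensions. We use inclusion--exclusion instead.

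Theorems~\ref{thm:main} and~\ref{thm:decay} are expected to hold for all $d>6$. We do not prove this, and the dimensions $7\le d\le18$ remain open. Sharper numerics may gain a few of them, but our first-order error term is too large near $d=7$.

\subsection{Outline of the paper}
Section~\ref{sec:diff} derives the differential inequalities, and Section~\ref{sec:diag} bounds their error term. Section~\ref{sec:boot} contains the bootstrap argument and proves the triangle condition. Section~\ref{sec:exp} develops the expansion and completes the proofs of both theorems.

\section{The differential inequalities}\label{sec:diff}
\subsection{The standard tools}
From now on $d\ge19$, and we abbreviate $\Omega=2d$ and $\varrho=\varrho(k)=1-\wh D(k)$. Integrals over $k$ refer to the uniform probability measure on $(-\pi,\pi]^d$. Constants $c,C>0$ may depend on $d$.

For $p<p_c$ the cluster size has an exponential tail, and $\chi(p)\to\infty$ as $p\nearrow p_c$~\cite{AB87,AN84,Men86}. Hence sums involving $\tau_p$ may be differentiated termwise, and Russo's formula reads
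\[ \partial_p\tau_p(x)=\sum_u\p_p(u\in\Piv(\orig,x)). \]
Here $\Piv(v,x)$ is the set of sites $u$ such that $v\lr x$ holds in $\omega\cup\{u\}$ but not in $\omega\setminus\{u\}$. We use the BKR inequality~\cite{BK85,Rei00}: under a product measure, the probability that several events occur on disjoint sets of sites is at most the product of their probabilities.

We also need two elementary bounds:
\begin{equation}\label{eq:elem}
\wh g_p(k)\ge(1-p)^{\Omega},\qquad\wh f(0)-\wh f(k)\le\varrho(k)\sum_x|x|^2f(x),
\end{equation}
where $f\ge0$ is invariant under the lattice symmetries. For the first, $pg_p(x-y)$ is the expected sum of the positive semi-definite kernels $\mathbf 1_K(x)\mathbf 1_K(y)$ over the components $K$ of $\omega$, and the singletons contribute $p(1-p)^\Omega\delta(x-y)$. For the second, symmetrize and use $1-\prod_i\cos(k_ix_i)\le\sum_ix_i^2(1-\cos k_i)$.

\begin{lemma}[Random walk bound]\label{lem:RW}
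For all $d\ge19$ and real $j\ge15$,
\[ P_j:=\Omega\int|\wh D|^j\le2.8\cdot10^6\,j^{-19/2}\,\e^{29/j}. \]
\end{lemma}
\begin{proof}
Let $I_0$ be the modified Bessel function. We claim that $\e^{-x}I_0(x)\le(2\pi(x-0.4))^{-1/2}$ for $x>0.4$. The ratio of the two sides tends to $1$ as $x\to\infty$. Its logarithmic derivative is $r-1+v$, where $r=I_0'/I_0$ and $v=1/(2x-0.8)$. Since $r'=1-r/x-r^2$, the derivative of $r-1+v$ at any of its zeros equals $0.6v^2(1-4v)/(1+0.8v)$. This is negative for $x<2.4$ and positive for $x>2.4$. At $x=2.4$ we have $r=0.753\ldots>1-v$. So $r-1+v$ is positive everywhere, which proves the claim.

The function $\wh D$ has a symmetric distribution, and $y^j\le(j/\e\lambda)^j\e^{\lambda y}$ for $y,\lambda>0$. Hence $P_j\le4d\,(j/\e\lambda)^jI_0(\lambda/d)^d$. Take $\lambda=\sqrt{2dj}$ and use $I_0(x)\le\e^{x^2/4}$, or take $\lambda=j+0.4d$ and use the claim. This gives
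\[ P_j\le4d\Big(\frac j{2\e d}\Big)^{j/2}\qquad\text{and}\qquad P_j\le4d\Big(\frac d{2\pi j}\Big)^{d/2}\e^{0.08d^2/j}. \]
The first bound decreases in $d$, and at $d=4j/3$ it is smaller than the second. The second has logarithmic derivative $\frac1d+\frac12+\frac12\log\frac d{2\pi j}+0.16\frac dj$, which is negative for $19\le d\le4j/3$. So $P_j$ is at most the second bound evaluated at $d=19$.
\end{proof}

\subsection{Definitions and preparatory statements}
\begin{definition}[Restricted clusters and connections]
Let $A\subseteq\Zd$ and $u,v,x\in\Zd$ with $u\ne v$.
\begin{enumerate}
\item The set $\langle A\rangle$ consists of $A$ and all neighbors of its sites.
\item The set $\widetilde\C^u(v)$ is the cluster of $v$ in $\omega\setminus\{u\}$.
\item We write $v\thr{A}x$ if $v\lr x$ and every occupied path from $v$ to $x$ has a site other than $v$ in $A$.
\end{enumerate}
\end{definition}

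The next lemma is the cutting-point lemma of~\cite[Section 2.2]{HM20}, in the form that we need.

\begin{lemma}[Cutting at a pivotal site]\label{lem:cut}
Let $B=\widetilde\C^u(v)$, and let the event $E\subseteq\{v\lr u\}$ be determined by $B$ and the labels in $B\setminus\{v\}$. Then
\[ \p_p\big(E\cap\{u\in\Piv(v,x)\}\big)=\E_p\Big[\mathbf 1_E\Big(\tau_p(x-u)-\p_p\big(u\thr{\langle B\rangle}x\big)\Big)\Big], \]
where $B$ is held fixed in the inner probability.
\end{lemma}
\begin{proof}
On $\{v\lr u\}$, the site $u$ is pivotal exactly when some occupied path from $u$ to $x\ne u$ has no site but $u$ in $\langle B\rangle$. Conditioning on $B$ and its labels reveals nothing outside $\langle B\rangle$.
\end{proof}

A cycle in $\Zd$ is \emph{induced} if two of its sites are adjacent only when they are consecutive.

\begin{lemma}[Closing a cycle]\label{lem:cycle}
Let $B$ be connected and $u\in\langle B\rangle\setminus B$. Let $\beta$ be a path from $u$ to $z\ne u$ that meets $\langle B\rangle$ exactly in $u$ and $z$.
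\begin{enumerate}
\item If $z\in B$, then $\beta$ is a single edge. In this case we set $\alpha=\beta$ and $S=\{z\}$.
\item If $z\notin B$, let $\alpha$ be shortest among the paths from $u$ to $z$ whose set $S$ of inner sites is a non-empty subset of $B$. Then $\alpha$ and a shortest path from $u$ to $z$ within the sites of $\beta$ form an induced cycle.
\end{enumerate}
\end{lemma}
\begin{proof}
If $z\in B$, its predecessor on $\beta$ lies in $\langle B\rangle$ and so equals $u$. In the second case, no inner site of $\beta$ lies in or next to $S$. Any other chord would shorten one of the two paths.
\end{proof}

\subsection{Derivation of the inequalities}
\begin{definition}[The cycle kernel]
Let $\omega,\omega'$ be independent configurations. For distinct sites $w,u,z$, let $Q(w,u,z)$ be the probability that some induced cycle through $w,u,z$ has its arcs $wu$ and $wz$ occupied in $\omega$ and its arc $uz$ occupied in $\omega'$. Set $Q=0$ if two of the sites coincide, and define
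\[ H_p(x)=\Omega\delta(x)+\sum_uQ(\orig,u,x). \]
\end{definition}

\begin{prop}[Differential inequalities]\label{prop:diff}
For $p<p_c$, we have $0\le\tau_p\ast\tau_p-\partial_p\tau_p\le g_p\ast H_p\ast g_p$.
\end{prop}
\begin{proof}
By Russo's formula and Lemma~\ref{lem:cut}, the middle term at $x$ is the sum over $u$ of the probability that $\orig\lr u$ in $\omega$ and $u\thr{\langle B\rangle}x$ in $\omega'$, where $B=\widetilde\C^u(\orig;\omega)$. In particular it is non-negative.

On this event, choose an $\omega'$-occupied path from $u$ to $x$. Let $z$ be its first site after $u$ in $\langle B\rangle$, and apply Lemma~\ref{lem:cycle} to the part up to $z$. Follow a path in $B$ from $\orig$ until it first meets $S$, at $w$. This path has probability at most $g_p(w)$, and the path from $z$ to $x$ has probability at most $g_p(x-z)$. If $z\in B$, then $w=z$, and $u$ is one of $\Omega$ neighbors of $z$. Otherwise the event defining $Q(w,u,z)$ occurs disjointly from the two paths. The BKR inequality completes the proof.
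\end{proof}

It is convenient to rescale. We set
\[ t=\Omega p,\qquad t_c=\Omega p_c,\qquad F_t=\tau_p/\Omega,\qquad\zeta(t)=\wh F_t(0),\qquad B_n(t)=\Omega\|F_t^{\ast n}\|_\infty. \]
Then $F_0=D$, and $B_n=\Omega\int\wh F_t^{\,n}$ for even $n$. Proposition~\ref{prop:diff} and a union bound over paths give
\begin{equation}\label{eq:hier}
\partial_tF_t^{\ast n}\le nF_t^{\ast(n+1)},\qquad F_t\le\sum_{j\ge1}t^{j-1}D^{\ast j}.
\end{equation}
In particular $t_c\ge1$.

\section{Diagrammatic bounds}\label{sec:diag}
The goal of this section is Proposition~\ref{prop:diag}. It bounds $H_p$ by explicit numbers and a remainder involving high convolution powers. Integrals from $0.9$ to $t$ are read as zero when $t\le0.9$. Define
\[ X(t)=\int_{0.9}^t(t-s)^{12}B_{16}(s)\dd s,\qquad
(\ell_0(t),\ell_2(t))=\begin{cases}(0.0264+0.085t,\ 0.123t)&\text{if }t\le0.9,\\(0.103+0.187(t-0.9),\ 0.242)&\text{if }t>0.9.\end{cases} \]

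\begin{prop}[Bounds on the cycle kernel]\label{prop:diag}
For $t<\min\{t_c,1.09\}$ and all $k$,
\begin{align}
\Omega^{-2}\wh H_p(0)&\le\ell_0(t)+1365X(t),\label{eq:H0}\\
\Omega^{-2}[\wh H_p(0)-\wh H_p(k)]&\le\ell_2(t)\varrho(k)+5824\int_{0.9}^t(t-s)^{12}[\wh F_s(0)-\wh F_s(k)]B_{15}(s)\dd s.\label{eq:Hk}
\end{align}
\end{prop}

\subsection{Splitting off the remainder}
Consider a cycle of length $j$ as in the definition of $Q(\orig,u,x)$. Each of its $j-3$ sites other than $\orig,u,x$ has a label at most $p$ in the relevant configuration. Call such a site \emph{late} if this label exceeds $0.9/\Omega$. A given cycle is occupied with at most $12$ late sites with probability $\Omega^{3-j}b_j(t)$, where
\[ b_j(t)=t^{j-3}\quad(t\le0.9),\qquad b_j(t)=\sum_{i=0}^{12}\binom{j-3}i(t-0.9)^i\,0.9^{j-3-i}\quad(t>0.9). \]
Let $H'(x)$ be the sum of these probabilities over all cycles and all $u$.

If there are at least $13$ late sites, take the $13$ with the largest labels, and let $q$ be the smallest of their labels. Together with $\orig,u,x$ they cut the cycle into $16$ disjoint paths that are occupied at parameter $q$. For $13$ given sites, the event that all labels are at most $p$ and the least lies in $\mathrm dq$ has probability $13(p-q)^{12}\dd q$. If $l$ of the $16$ paths form the arc $\orig x$, there are $15-l$ choices for the position of $u$. By the BKR inequality, $H_p\le\Omega\delta+H'+H''$ with
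\[ \Omega^{-2}H''(x)=13\,\Omega\int_{0.9}^t(t-s)^{12}\sum_{l=1}^{14}(15-l)F_s^{\ast l}(x)F_s^{\ast(16-l)}(x)\dd s. \]
Summing over $x$ gives the term $13\cdot105\,X=1365X$ in~\eqref{eq:H0}.

For~\eqref{eq:Hk}, put $a=\wh F_s(k'+k)$ and $b=\wh F_s(k')$. Then
\[ \sum_x[1-\cos(k\cdot x)]F_s^{\ast l}(x)F_s^{\ast(16-l)}(x)=\frac12\int(a^l-b^l)(a^{16-l}-b^{16-l})\dd k'. \]
We have $a^l-b^l=l(a-b)\E[U^{l-1}]$ with $U$ uniform between $a$ and $b$. By H\"older's inequality, the integrand is therefore at most $\frac{l(16-l)}{15}(a-b)(a^{15}-b^{15})$. So the sum is at most $\min\{l,16-l\}$ times its value for $l=1$, and that value is at most $[\wh F_s(0)-\wh F_s(k)]B_{15}(s)/\Omega$. For even $j$,
\begin{equation}\label{eq:weights}
\sum_{l=1}^{j-2}(j-1-l)\min\{l,j-l\}=\binom{j-1}2\frac{j^2}{4(j-1)}.
\end{equation}
This equals $448$ for $j=16$, which gives the integral term in~\eqref{eq:Hk}.

\subsection{Counting induced cycles}
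We orient each cycle so that, starting from $\orig$, it reaches $x$ before $u$. If $x$ is reached after $l$ steps, then $u$ has $j-1-l$ possible positions. We bound the number of oriented induced cycles of even length $j$ from $\orig$ by the size $c_j$ of a larger family of closed walks. In each family, the average of $|x|^2$ after $l$ steps is at most $\min\{l,j-l\}$.

\underline{Case $j=4$.} We count exactly, and $c_4=\Omega(\Omega-2)$.

\underline{Case $6\le j\le24$.} The steps of a closed walk can be matched in pairs of opposite steps. In an induced cycle, opposite steps cannot be at cyclic distance $1$ or $2$. So we obtain a perfect matching of a $(j-5)$-regular graph on $j$ vertices. By the Kahn--Lov\'asz theorem~\cite{AF08}, such a graph has at most $m_j=\lfloor((j-5)!)^{j/(2j-10)}\rfloor$ perfect matchings. For each matching we assign directions to the pairs freely, so $c_j\le m_j\Omega^{j/2}$. The average of $|x|^2$ is the number of pairs with exactly one member among the first $l$ steps.

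\underline{Case $j\ge26$.} We use all closed walks, so $c_j=\Omega^{j-1}P_j$. The steps are exchangeable with sum zero, so the average of $|x|^2$ is $l(j-l)/(j-1)$.

\smallskip
Set $a_j=\binom{j-1}2c_j\Omega^{1-j}$. By~\eqref{eq:weights},
\begin{equation}\label{eq:sums}
\Omega^{-2}\sum_xH'(x)\le\sum_ja_jb_j(t),\qquad\Omega^{-2}\sum_x|x|^2H'(x)\le\sum_j\frac{j^2}{4(j-1)}a_jb_j(t).
\end{equation}
For $j\le24$ our bound on $a_j$ decreases in $\Omega$. Taking $\Omega=38$ gives the following upper bounds.
\begin{center}\small
\begin{tabular}{c|ccccccccccc}
$j$&4&6&8&10&12&14&16&18&20&22&24\\\hline
$m_j$&--&1&10&120&1491&21100&337400&$6.04\cdot10^6$&$1.2\cdot10^8$&$2.61\cdot10^9$&$6.18\cdot10^{10}$\\
$10^5a_j$&7480&693&383&208&104&55&31&19&13&9&7
\end{tabular}
\end{center}
Since $b_j(t)\le t^{j-3}$, these terms contribute to the two sums in~\eqref{eq:sums} at most $0.0764$ and $0.1096$ when $t=0.9$, and at most $0.1070$ and $0.1774$ when $t=1.09$.

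For $j\ge26$, Lemma~\ref{lem:RW} gives $a_j\le9.3\cdot10^{-5}(26/j)^{15/2}$, and we have $j^2/(4(j-1))\le0.26j$. When $t=0.9$, these terms contribute at most $0.0001$ and $0.0004$. When $t=1.09$, the binomial theorem gives
\[ b_j(1.09)\le\min\{1.09^{j-3},1.9^{12}\}\le7.5\,(j/26)^{9/2}. \]
The last inequality holds at $j=26$ and $j=92$, in between by convexity in $\log j$, and for $j\ge94$ by monotonicity. Hence $a_jb_j(1.09)\le7\cdot10^{-4}(26/j)^3$. A sum of a convex function over even $j\ge26$ is at most half its integral from $25$, so these terms contribute at most $0.005$ and $0.064$.

Finally, $b_j(t)\le(t/0.9)b_j(0.9)$ on $[0,0.9]$, and $b_j$ is convex and increasing on $[0.9,1.09]$. The term $\Omega\delta$ contributes at most $1/38$ to~\eqref{eq:H0}. Together with~\eqref{eq:elem}, this proves Proposition~\ref{prop:diag}.\qed

\begin{lemma}[Initial values]\label{lem:init}
We have $B_{15}(0.9)\le1000$ and $B_{16}(0.9)\le4000$.
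\end{lemma}
\begin{proof}
Lemma~\ref{lem:RW} gives $P_j\le7.23\cdot10^5/\prod_{i=1}^9(j-i)$ for $j\ge15$. By~\eqref{eq:hier}, for $n\ge15$,
\[ B_n(0.9)\le\sum_{j\ge n}\binom{j-1}{n-1}0.9^{j-n}P_j\le7.23\cdot10^5\,\frac{(n-10)!}{(n-1)!}\,10^{n-9}.\qedhere \]
\end{proof}

\section{Bootstrap analysis}\label{sec:boot}
\subsection{The bootstrap function}
Our bootstrap function is $f(t)=1365X(t)$. It is continuous on $[0,t_c)$ and vanishes on $[0,0.9]$.

\begin{prop}[Improvement of the bound]\label{prop:boot}
Let $0.9\le t^\star<\min\{t_c,1.09\}$. If $f\le0.004$ on $[0,t^\star]$, then $f\le0.003$ on $[0,t^\star]$.
\end{prop}

Until the end of its proof, we assume that $f\le0.004$ on $[0,t^\star]$ and consider only $t\le t^\star$. We write
\[ \kappa=p^2\wh H_p(0),\qquad\kappa_k=p^2[\wh H_p(0)-\wh H_p(k)],\qquad\nu=\chi-1=t\zeta,\qquad r=\nu/\chi,\qquad G=t+1/\zeta. \]
Note that $G=\chi/\zeta$ and $t=rG$.

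\subsection{Consequences of the diagrammatic bounds}
\begin{lemma}[Growth of the susceptibility]\label{lem:chi}
For $s\le t$,
\[ G(t)\le1.0892,\qquad\kappa\le0.17,\qquad0.83\,\zeta^2\le\zeta'\le\zeta^2,\qquad(t-s)\zeta(s)\le1/0.83. \]
Moreover, $G\le1.062$ on $[0,0.9]$. In particular $\zeta(0.9)\ge6.17$ and $\nu(0.9)>5.5$.
\end{lemma}
\begin{proof}
Summing Proposition~\ref{prop:diff} over $x$ gives $0\le G'=1-\zeta'/\zeta^2\le G^2(\ell_0+f)$. As $G(0)=1$, we get $1/G(t)\ge1-\int_0^t(\ell_0+f)$. The integral is at most $0.0582$ for $t\le0.9$ and at most $0.08189$ in general. This proves the bounds on $G$. Since $\ell_0+f\le0.143$, both $G'$ and $\kappa$ are at most $1.09^2\cdot0.143<0.17$. The bound on $(t-s)\zeta(s)$ follows by integrating $(1/\zeta)'\le-0.83$.
\end{proof}

We may thus use $\nu$ as the independent variable. For $k\ne0$, define
\[ Y=\frac{\chi}{\wh g_p(k)}-1,\qquad\sigma(\nu)=\begin{cases}\nu\exp\{-0.35[\log(1+\nu)-r]\}&\text{if }\nu\le5.5,\\\sigma(5.5)\,(\nu/5.5)^{0.43}&\text{if }\nu>5.5.\end{cases} \]
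Then $\sigma(5.5)\ge3.84$, and $\nu/\sigma\le1.44$ for $\nu\le5.5$. The logarithmic derivative $\mathrm d\log\sigma/\mathrm d\log\nu$ equals $1-0.35r^2$ on the first range and $0.43$ on the second. If $g_p$ were a random walk Green's function, $Y$ would equal $\nu\varrho$. The next lemma is a weaker lower bound of this kind.

\begin{lemma}[Decay of a Fourier mode]\label{lem:spread}
We have $Y\ge\min\{2/3,\sigma\varrho\}$. For $\nu\ge5.5$, also $Y\ge\min\{2/3,c\nu^{0.62}\varrho\}$.
\end{lemma}
\begin{proof}
In terms of $g_p$, Proposition~\ref{prop:diff} reads
\[ 0\le g_p\ast g_p-g_p-p\partial_pg_p\le p^2g_p\ast H_p\ast g_p. \]
Let $\mu=\wh g_p(k)/\chi$. Multiplying by $1-\cos(k\cdot x)$ and summing gives
\[ p\partial_p[\chi(1-\mu)]\ge\chi^2\big[(1-\kappa)(1-\mu^2)-\mu^2\kappa_k\big]-\chi(1-\mu). \]
The left-hand side is non-negative, and $0<p\partial_p\nu\le\chi\nu$. It follows that
\[ -\nu\frac{\mathrm d\mu}{\mathrm d\nu}\ge\mu(1-\mu)-\kappa(1-\mu^2)-\mu^2\kappa_k. \]
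Since $Y=1/\mu-1$, this is
\begin{equation}\label{eq:ODE}
\nu\frac{\mathrm dY}{\mathrm d\nu}\ge Y-\kappa Y(2+Y)-\kappa_k.
\end{equation}
As $\kappa_k\le2\kappa$, the right-hand side at $Y=2/3$ is at least $2/3-0.17\cdot34/9>0$. So once $Y$ reaches $2/3$, it never drops below this value. It remains to consider the time before this happens.

Fix a small $\varepsilon>0$. As $\nu\to0$ we have $Y\sim\nu\varrho$. Suppose that $Y\ge(1-\varepsilon)\sigma\varrho$ up to the present time, and that $Y$ has been non-decreasing. We show that then
\begin{equation}\label{eq:barrier}
\frac{\mathrm d\log Y}{\mathrm d\log\nu}>\frac{\mathrm d\log\sigma}{\mathrm d\log\nu}>0.
\end{equation}
Both properties therefore persist, and $\varepsilon\to0$ gives the first claim.

\underline{The range $\nu\le5.5$.} Here $t\le0.9$, $r\le0.847$ and $t\le1.062r$. By Proposition~\ref{prop:diag}, $\kappa\le t^2\ell_0$ and $\kappa_k\le t^2\ell_2\varrho$. Using $r/\sigma\le1.44(1-r)$, we find
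\[ \tfrac83t^2\ell_0+t^2\ell_2/\sigma\le r^2(0.08+0.272r)+0.213r^2(1-r)\le0.344r^2. \]
Together with~\eqref{eq:ODE}, this proves~\eqref{eq:barrier}.

\underline{The range $\nu\ge5.5$.} For $0.9\le s\le t$, monotonicity of $Y$ gives
\[ \wh F_s(0)-\wh F_s(k)=\frac{\zeta(s)(1-\mu(s))}{r(s)}\le\frac{\zeta(s)Y(t)}{0.846}. \]
By~\eqref{eq:hier}, $B_{15}(s)\le B_{15}(0.9)+15\int_{0.9}^sB_{16}$. With Lemma~\ref{lem:init}, this yields
\[ \int_{0.9}^t(t-s)^{11}B_{15}(s)\dd s\le\frac{1000\cdot0.19^{12}}{12}+\frac{15}{12}X(t)\le3.85\cdot10^{-6}. \]
Hence, by~\eqref{eq:Hk} and Lemma~\ref{lem:chi},
\begin{equation}\label{eq:kappak}
\kappa_k\le1.09^2\Big(0.242\,\varrho+\frac{5824\cdot3.85\cdot10^{-6}}{0.846\cdot0.83}\,Y\Big)\le0.288\,\varrho+0.04\,Y.
\end{equation}
Since $\frac83\cdot0.17+0.288/3.84+0.04<0.57$, we obtain~\eqref{eq:barrier} again.

For the second claim, \eqref{eq:ODE} and~\eqref{eq:kappak} show that, as long as $Y<2/3$,
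\[ \frac{\mathrm d\log Y}{\mathrm d\log\nu}\ge0.62-0.17Y-\frac{0.288}{\sigma}. \]
Both $Y$ and $\sigma$ have logarithmic derivative at least $0.43$. So the last two terms have bounded integrals with respect to $\log\nu$, uniformly in $k$.
\end{proof}

\subsection{Completing the bootstrap argument}
Let $\varphi=\wh F_t(k)/\zeta$, so that $\varphi\le\wh g_p(k)/\chi=1/(1+Y)$. For even $n$, the bound~\eqref{eq:hier} gives
\begin{equation}\label{eq:closure}
B_n'\le n\Omega\int\wh F_t^{\,n+1}\le0.6\,n\zeta B_n+n\zeta^{n+1}J_n,\qquad\text{where}\quad J_n=\Omega\int\varphi^n(\varphi-0.6)_+.
\end{equation}
Only modes with $Y<2/3$ contribute to $J_n$, and Lemma~\ref{lem:spread} confines these to a small neighborhood of $k=0$.

\begin{proof}[Proof of Proposition~\ref{prop:boot}]
Let $t\ge0.9$ and $a=\sigma\varrho$. If $\varphi>0.6$, then $a<2/3$ and $\varphi\le1/(1+a)$, so
\[ \varphi^{16}(\varphi-0.6)\le0.6\,(\tfrac23-a)(1+a)^{-17}\le0.51\,\e^{-17a}. \]
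For the last step, note that $(\frac23-a)(\e^a/(1+a))^{17}$ is maximal on $[0,\frac23]$ at the root $a=0.487\ldots$ of $17a(\frac23-a)=1+a$, where its value is $0.833\ldots$. Also $\varrho<0.174$, so $\e^{-17\varrho}\le\wh D^{15}$. Therefore $J_{16}\le0.255\,P_{15\sigma}$. Since $\nu\ge0.9\zeta$, we have $15\sigma\ge57(\zeta/6.12)^{0.43}$, and Lemma~\ref{lem:RW} gives
\[ J_{16}\le2.5\cdot10^{-11}(\zeta/6.12)^{-4}. \]

Now integrate by parts, and use~\eqref{eq:closure} and Lemmas~\ref{lem:init} and~\ref{lem:chi}:
\begin{align*}
13X(t)&=(t-0.9)^{13}B_{16}(0.9)+\int_{0.9}^t(t-s)^{13}B_{16}'(s)\dd s\\
&\le4000\cdot0.19^{13}+\frac{9.6}{0.83}X(t)+\frac{16}{0.83^{14}}\int_{6.12}^\infty2.5\cdot10^{-11}\,\zeta^2(\zeta/6.12)^{-4}\dd\zeta.
\end{align*}
Thus $1.43X(t)\le1.69\cdot10^{-6}+1.26\cdot10^{-6}$, and $f(t)=1365X(t)<0.003$.
\end{proof}

By continuity, $f\le0.003$ for all $t<\min\{t_c,1.09\}$. For such $t$ we have $t\le G(t)\le1.0892$, so $t_c<1.09$. Hence Lemmas~\ref{lem:chi} and~\ref{lem:spread} hold on all of $[0,t_c)$. In particular $\chi(p)$ is comparable to $(p_c-p)^{-1}$.

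\begin{lemma}[Weighted square diagram]\label{lem:square}
Let $g_p^{[2]}(x)=|x|^2g_p(x)$. Uniformly in $p<p_c$,
\[ \|g_p^{\ast4}\|_\infty+\|g_p^{[2]}\ast g_p^{\ast3}\|_\infty\le C. \]
Moreover, the triangle condition holds.
\end{lemma}
\begin{proof}
By the second bound of Lemma~\ref{lem:spread}, the set $\{\varphi>0.6\}$ has volume at most $C\zeta^{-0.62\cdot19/2}$. So $J_{22}\le C\zeta^{-5.8}$. We have $\mathrm dt\le\mathrm d\zeta/(0.83\zeta^2)$ and $0.6\cdot22/0.83<16.2$. Integrating~\eqref{eq:closure} thus gives $B_{22}\le C\zeta^{16.2}$.

Let $F_t^{[2]}(x)=|x|^2F_t(x)$ and $W_n=\|F_t^{[2]}\ast F_t^{\ast(n-1)}\|_\infty$. By~\eqref{eq:hier} and symmetry, $\partial_t\|F_t^{[2]}\|_1\le2\zeta\|F_t^{[2]}\|_1$. Hence $\|F_t^{[2]}\|_1\le\zeta^{2.41}$ and $W_{23}\le C\zeta^{18.61}$. Also $\partial_tF_t^{[2]}\le4F_t^{[2]}\ast F_t$, so
\[ W_n(t)\le W_n(0)+(n+3)\int_0^tW_{n+1}(s)\dd s. \]
By downward induction, $W_n\le C\zeta^{n-4.39}$ for $5\le n\le23$, and $W_n\le C$ for $n\le4$. As $F_t\le F_t^{[2]}$ and $g_p=\delta+tF_t$, the stated bound follows. Finally, $\tau_p(x)$ increases to $\tau_{p_c}(x)$ as $p\nearrow p_c$, so $\triangle_{p_c}<\infty$ by monotone convergence.
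\end{proof}

\section{The expansion}\label{sec:exp}
\subsection{Derivation of the expansion}
Let $q<p<p_c$ and $h=p-q$. Occupation refers to the parameter $p$, and a site is \emph{marked} if its label lies in $(q,p]$. Let $E(v,u;A)$ be the event that $v\thr Au$ and that no marked $u'\in\Piv(v,u)$ satisfies $v\thr Au'$.

\begin{definition}[Expansion coefficients]
Let $\omega_0,\omega_1,\ldots$ be independent labeled configurations, and let a subscript $i$ indicate an event in $\omega_i$. With $u_{-1}=\orig$, $u_n=x$, $A_{-1}=\Zd$ and $A_i=\langle\widetilde\C^{u_i}(u_{i-1};\omega_i)\rangle$, set
\begin{equation}\label{eq:Pi}
\Pi^{(n)}(x)=h^n\sum_{u_0,\ldots,u_{n-1}}\p\Big(\bigcap_{i=0}^nE(u_{i-1},u_i;A_{i-1})_i\Big),\qquad\Pi=\sum_{n\ge0}(-1)^n\Pi^{(n)}.
\end{equation}
\end{definition}

Partition the event $\{v\thr Ax\}$ according to the first marked $u\in\Piv(v,x)$ with $v\thr Au$, if there is one. Whether $u$ is pivotal does not depend on its label. So Lemma~\ref{lem:cut} gives, with $A'=\langle\widetilde\C^u(v)\rangle$,
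\[ \p(v\thr Ax)=\p(E(v,x;A))+h\sum_u\E\Big[\mathbf 1_{E(v,u;A)}\big(\tau_p(x-u)-\p(u\thr{A'}x)\big)\Big]. \]
Start from $v=\orig$ and $A=\Zd$, and iterate. After extracting $\Pi^{(n)}$, the remainder is at most $h\Pi^{(n)}\ast\tau_p$ in absolute value. Therefore, whenever $\sum_n\|\Pi^{(n)}\|_1<\infty$,
\begin{equation}\label{eq:OZ}
\tau_p=\Pi+h\,\Pi\ast\tau_p.
\end{equation}

\subsection{Bounds on the coefficients}
A connection at parameter $q$ has no marked pivotal site, so $\Pi^{(0)}\ge\tau_q$. A \emph{link} is a path, possibly a single site, all of whose sites are occupied and whose inner sites are unmarked. A link from $\orig$ to $x$ exists with probability $L(x)$, where $L=p\delta+p^2\tau_q$.

\begin{prop}[Bounds on the coefficients]\label{prop:Pi}
For $q$ close enough to $p_c$ and $q<p<p_c$, there is a lattice-symmetric function $\Lambda\ge0$ such that
\begin{equation}\label{eq:Pibound}
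p^2\Big(\sum_{n\ge0}\Pi^{(n)}-\tau_q\Big)\le\sum_{j\ge1}L\ast(\Lambda\ast L)^{\ast j}.
\end{equation}
It satisfies $\wh\Lambda(0)\le h\wh H_p(0)+Ch^2$ and $\sum_x|x|^2\Lambda(x)\le Ch$, with $C$ independent of $q$ and $p$.
\end{prop}
\begin{proof}
The event in~\eqref{eq:Pi} does not depend on the label of $\orig$ in $\omega_0$ or on that of $x$ in $\omega_n$. We account for the factor $p^2$ by requiring these two sites to be occupied.

\underline{Step 1: Choice of paths.} We select disjoint paths in $\omega_i$ for $i=n,n-1,\ldots,0$ in turn. Write $v=u_{i-1}$, $u=u_i$, $A=A_{i-1}$ and $B=\widetilde\C^u(v;\omega_i)$. If $i<n$, the previous round has produced a site $z'\ne u$ and an $\omega_{i+1}$-occupied path from $u$ to $z'$ that meets $\langle B\rangle$ only in its endpoints. We then take $\alpha$ and $S$ from Lemma~\ref{lem:cycle}. If $i=n$, we set $S=\varnothing$.

We first construct a path $\gamma$ from $v$ to a site $w$. If $v\in S$, let $w=v$. Otherwise, add to the graph on $B\cup\{u\}$ a vertex $\star$ adjacent to all of $S\cup\{u\}$. Let $b_1,\ldots,b_m$ be the vertices separating $b_0=v$ from $\star$, in order. All of them except possibly $u$ are pivotal for $v\lr u$, and only $b_m$ can lie in $S\cup\{u\}$. Let $b_s$ be the last of them that is marked and not in $S\cup\{u\}$, with $s=0$ if there is none. By the definition of $E(v,u;A)$, some occupied path from $v$ to $b_s$ has no site but $v$ in $A$. We start $\gamma$ with this path.

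By Menger's theorem, consecutive vertices of $b_s,\ldots,b_m,\star$ are adjacent or are joined by two internally disjoint paths. Paths for different pairs have disjoint interiors and avoid the initial part of $\gamma$. We extend $\gamma$ up to $b_m$, using for each pair a path without marked inner sites if one is available. If both paths have marked inner sites, we use one, keep the other as well, and call the two together a \emph{bubble}. The last pair $b_m,\star$ is treated as follows.
\begin{enumerate}
\item[(a)] If $b_m\in S\cup\{u\}$, set $w=b_m$. For $i=n$ this always happens, with $w=u$. For $i<n$ we then have $w\in S$, since $S$ can be reached without $u$.
\item[(b)] Otherwise there are two paths from $b_m$ to $S\cup\{u\}$, disjoint apart from $b_m$, which we stop on arrival. One of them ends in $S$. If it has no marked inner site, append it to $\gamma$ and let $w$ be its end.
\item[(c)] If it has a marked inner site, set $w=b_m$. Prolong the two paths along $\alpha$ in opposite directions, one to $u$ and one to $z'$.
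\end{enumerate}
For $i<n$ we now have a \emph{fork}: two occupied paths from $w$ to $u$ and to $z'$, disjoint from each other and from everything else apart from $w$. In case (c), one branch has a marked inner site. In all other cases we take as branches the two parts into which $w$ cuts $\alpha$, and call the fork \emph{regular}.

For $i=0$ we have $s=0$, and we set $e=v$. For $i\ge1$, the path $\gamma$ followed by the branch to $u$ is an occupied path from $v$ to $u$. Let $z$ be its first site other than $v$ in $A$. This site comes after $b_s$, and the part from $v$ to $z$ is passed to the next round. There are three types.
\begin{enumerate}
\item[(I)] $z\notin\gamma$. We keep only the four paths $v\to w$, $w\to z$, $z\to u$ and $w\to z'$.
\item[(II)] $z\in\gamma$ is not an inner site of a bubble. We keep the path $v\to z$ and everything from $e:=z$ onward.
\item[(III)] $z$ is an inner site of a bubble from $b$ to $e$. We keep the paths $v\to b$, $b\to z$ and $z\to e$, the other side of this bubble, and everything from $e$ onward.
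\end{enumerate}
Except in type I, the part from $e$ to $w$ is an alternating sequence of links and bubbles that starts and ends with a link.

\underline{Step 2: The kernel $\Lambda$.} Taking all configurations together, we have a sequence of links from $\orig$ to $x$. Between consecutive links lies either a bubble or a \emph{junction}. A junction consists of a fork, then $m\ge0$ configurations of type I, then the part before $e$ of a configuration of type II or III. It carries a factor $h$ for each of its $m+1$ sites $u_i$. By the BKR inequality, \eqref{eq:Pibound} holds when $\Lambda(x)$ is the sum of the following bounds on bubbles and junctions from $\orig$ to $x$. The term with a single link occurs only for $n=0$ and $x\ne\orig$, and it cancels against $p^2\tau_q$.

Write $g=g_p$, and note that $\tau_p\le Cg$. Let $\tau^\dagger(x)\le\min\{\tau_p(x),h\tau_p^{\ast2}(x)\}$ be the probability of an occupied path from $\orig$ to $x$ with a marked inner site. Define $f_0(w,z)=\delta(w)\delta(z)$ and
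\[ f_{m+1}(w',z')=h\,g(z'-w')\sum_{w,z}f_m(w,z)\,g^{\ast2}(w'-z)\,g(z'-w). \]
The bounds are:
\begin{enumerate}
\item $\tau^\dagger(x)^2$ for a bubble;
\item $hH_p(x)$ for a regular fork followed directly by type II, by Lemma~\ref{lem:cycle};
\item $Ch[\tau^\dagger(x)g^{\ast2}(x)+g(x)(\tau^\dagger\ast g)(x)]$ for any other fork followed directly by type II;
\item $C^{m+1}f_{m+1}(x,x)$ for a junction with $m\ge1$ that ends in type II;
\item $C^{m+1}\sum_{b,z}f_{m+1}(b,z)\tau^\dagger(x-b)g(x-z)$ for a junction with $m\ge0$ that ends in type III.
\end{enumerate}

\underline{Step 3: Summation.} By Lemma~\ref{lem:square}, $\|f_{m+1}\|_1\le h\|g^{\ast4}\|_\infty\|f_m\|_1\le Ch\|f_m\|_1$. In items 1, 3 and 5 we use $\tau^\dagger\le Chg^{\ast2}$. For small $h$, all items except the second then have total mass at most $Ch^2$.

For the second moment, items 1--3 are at most $Ch\,g(x)g^{\ast2}(x)$, and Lemma~\ref{lem:square} applies. In items 4 and 5, the factors $g(z'-w)$, $g(z'-w')$ and $g(x-z)$ contain a route from $\orig$ to $x$ with at most $2m+3$ steps. So $|x|^2$ is at most $2m+3$ times the sum of the squared steps. Each resulting term has one $g$ replaced by $g^{[2]}$, and Lemma~\ref{lem:square} applies again. The total is at most $\sum_{m\ge0}(2m+3)^2(Ch)^{m+1}\le C'h$.
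\end{proof}

\subsection{Proof of the infra-red bound}
By Lemma~\ref{lem:chi}, $h\wh\tau_q(0)\le1/0.83$ and $p^2\wh H_p(0)\le0.17$. Hence, for $q$ close to $p_c$,
\[ T:=\wh L(0)\wh\Lambda(0)\le0.17/0.83+Ch\le0.21. \]
So the series in~\eqref{eq:Pibound} is summable and~\eqref{eq:OZ} holds. The right-hand side of~\eqref{eq:Pibound} also bounds $p^2|\Pi-\tau_q|$. With $\mu=\wh L(k)/\wh L(0)$ and $\lambda=\wh\Lambda(k)/\wh\Lambda(0)$, this gives
\begin{equation}\label{eq:lower}
\frac{p^2}{\wh L(0)}\big[\wh\Pi(0)-\wh\Pi(k)\big]\ge1-\mu-\sum_{j\ge1}T^j(1-\mu^{j+1}\lambda^j).
\end{equation}
Let $Y$ and $\sigma$ be evaluated at the parameter $q$. Since $p\ge q$, we have $\mu\le1/(1+Y)$. By~\eqref{eq:elem} we have $\wh\tau_q\ge-1/q$, so $\mu\ge-0.6$ for $q$ close to $p_c$.

If $|\mu|\le0.6$, the right-hand side of~\eqref{eq:lower} is at least $0.4-\sum_{j\ge1}0.21^j(1+0.6^{j+1})>0.04$.

If $\mu>0.6$, then $Y<2/3$, and Lemma~\ref{lem:spread} gives $1-\mu\ge\mu Y\ge0.6\sigma\varrho$. We use
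\[ 1-\mu^{j+1}\lambda^j\le(j+1)(1-\mu)+j(1-\lambda),\qquad\sum_{j\ge1}(j+1)T^j\le0.61. \]
By~\eqref{eq:elem} and Proposition~\ref{prop:Pi}, $T(1-\lambda)\le Ch\wh L(0)\varrho\le C\varrho$. So the right-hand side of~\eqref{eq:lower} is at least $(0.23\sigma-C)\varrho$. Here $C$ is independent of $q$, while $\sigma\to\infty$ as $q\nearrow p_c$.

We may therefore fix any $q$ close enough to $p_c$, and from now on constants may depend on $q$. Uniformly in $p\in(q,p_c)$,
\[ c\varrho\le\wh\Pi(0)-\wh\Pi(k)\le C\varrho,\qquad c\le\wh\Pi(0)\le C. \]
The remaining bounds here follow directly from Proposition~\ref{prop:Pi} and $T\le0.21$. Solving~\eqref{eq:OZ} gives
\begin{equation}\label{eq:solved}
\wh\tau_p(k)=\frac{\wh\Pi(k)}{1-h\wh\Pi(k)},\qquad1-h\wh\Pi(k)=\frac{\wh\Pi(0)}{\wh\tau_p(0)}+h\big[\wh\Pi(0)-\wh\Pi(k)\big].
\end{equation}
For $p\ge(q+p_c)/2$, this proves the upper bound in~\eqref{eq:IR}, and the lower bound for $k$ near $0$. In all other cases, \eqref{eq:IR} follows from $(1-p)^\Omega\le\wh g_p\le\chi$. Together with Section~\ref{sec:boot}, this proves Theorem~\ref{thm:main}.\qed

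\smallskip
Letting $k\to0$ in $1/\wh\tau_p(k)-1/\wh\tau_p(0)=1/\wh\Pi(k)-1/\wh\Pi(0)$ also shows that, for $p$ near $p_c$,
\begin{equation}\label{eq:gyration}
c\,\chi(p)^2\le\sum_x|x|^2\tau_p(x)\le C\chi(p)^2.
\end{equation}

\subsection{Decay at the critical point}\label{sec:decay}
We first prove an upper bound, then use it to control $\Pi$ pointwise, and finally apply a deconvolution theorem.

\begin{lemma}[Pointwise upper bound]\label{lem:point}
For $p\le p_c$ and all $x$, we have $\tau_p(x)\le C(1+|x|)^{2-d}$.
\end{lemma}
\begin{proof}
Let $M_j=\sum_xx_1^{2j}F_t(x)$. Then $M_0=\zeta$, and $M_1\le C\zeta^2$ by~\eqref{eq:gyration}. By~\eqref{eq:hier} and symmetry, $M_j'\le\sum_{i=0}^j\binom{2j}{2i}M_iM_{j-i}$. As $2/0.83<3$, induction gives $M_j\le C_j\zeta^{j+1}$ for all $j$. By~\eqref{eq:solved}, $\|F_t^{\ast d}\|_\infty\le\int|\wh F_t|^d\le C\zeta^{d/2}$. Among $d+1$ steps leading to $x$, one has length at least $|x|/(d+1)$. Hence
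\[ F_t^{\ast(d+1)}(x)\le C\zeta^{1+d/2}\min\{1,\zeta/|x|^2\}^d. \]
For $|x|>d$ we have $F_0^{\ast n}(x)=0$ for all $n\le d$. Iterating~\eqref{eq:hier} and using Lemma~\ref{lem:chi}, we get
\[ F_t(x)\le d\int_0^t(t-s)^{d-1}F_s^{\ast(d+1)}(x)\dd s\le C\int_1^\infty\zeta^{-d/2}\min\{1,\zeta/|x|^2\}^d\dd\zeta\le C|x|^{2-d}. \]
The bound extends to $p_c$ by left-continuity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
We estimate the diagrams in the manner of~\cite{HHS03}. Let $\psi(x)=(1+|x|)^{4-d}$. Lemma~\ref{lem:point} gives $g\le g^{\ast2}\le C\psi$, and $\|\psi\ast g\ast\psi\|_\infty\le C$ because $d>10$. Also $\psi(a)\psi(b)\le C\psi(a+b)[\psi(a)+\psi(b)]$. Hence
\[ \sum_{w,z}\psi(w)\psi(z'-w)\,g(z-w)\,\psi(z)\psi(w'-z)\le C\psi(z')\psi(w'). \]
By induction, $f_m(w,z)\le(Ch)^m\psi(w)\psi(z)g(z-w)$, with $C$ independent of $q$. Fix $q$ so close to $p_c$ that the resulting series converge. Then the five items in the proof of Proposition~\ref{prop:Pi} sum to $\Lambda\le C\psi^2$.

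The function $L$ decays exponentially, uniformly in $p$. In $L\ast(\Lambda\ast L)^{\ast j}(x)$, one of the $2j+1$ steps has length at least $|x|/(2j+1)$. So this term is at most $Cj^{2d}\,0.21^j\psi(x)^2$, and~\eqref{eq:Pibound} gives
\[ |\Pi(x)|\le C(1+|x|)^{8-2d}\qquad\text{uniformly in }p\in(q,p_c). \]

Let $p\nearrow p_c$ along a sequence for which $\Pi$ converges pointwise, and hence in $\ell^1$. Let $K$ be the limit of $\delta-h\Pi$. By~\eqref{eq:solved}, $\wh K(0)=0$ and $\wh K(k)\ge c|k|^2$. By dominated convergence,
\[ \delta(x)+(p_c-q)\tau_{p_c}(x)=\int\frac{\e^{-\mathrm ik\cdot x}}{\wh K(k)}\dd k. \]
In particular, $\wh\tau_{p_c}$ is continuous away from $0$ and inherits the infra-red bound.

We now use the following theorem of Liu and Slade~\cite[Theorem 1.2]{LS24}, a version of a lemma of Hara~\cite{Har08}. Let $d>8$ and $\rho>(d-8)/2$. Suppose that $K$ is lattice-symmetric with $|K(x)|\le C(1+|x|)^{-(d+2+\rho)}$, $\wh K(0)=0$ and $\wh K(k)\ge c|k|^2$. Then the last integral equals $A'|x|^{2-d}+O(|x|^{2-d-s})$ for some $A'>0$ and every $s<\min\{2,\rho-(d-8)/2\}$. In our case $\rho=d-10$, so every $s<2$ is allowed.
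\end{proof}

\end{document}
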